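\documentclass[12pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\St}{\mathrm{St}}
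\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\vol}{vol}

\title[The third Chern class of a nef cotangent bundle]{Nef logarithmic cotangent bundles, the third Chern class, and the Euler characteristic of threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D$ be a simple normal crossing divisor on a smooth projective variety $X$ of dimension $n\geq 3$, and suppose that $\Omega^1_X(\log D)$ is nef. We prove that $(K_X+D)^n$ is at most $(4n)^{13}$ times the degree of the third Chern class of this bundle. In particular, a threefold of general type with nef cotangent bundle has strictly negative Euler characteristic. This settles, in dimension three, the form of the Li--Zheng complex Hopf conjecture in which the curvature hypothesis is replaced by nefness. It also shows that such threefolds with a given Euler characteristic have finitely many deformation types. A further application bounds the Euler characteristic of the local Euler obstruction of a singular threefold.
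\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

Positivity of the cotangent bundle of a variety restricts the sign of its Euler characteristic. If $X$ is a smooth projective $n$-fold with $\Omega^1_X$ ample, then $(-1)^n\chi(X)>0$ by Bloch and Gieseker \cite{BG}. If $\Omega^1_X$ is only nef, the inequalities of Fulton--Lazarsfeld \cite{FL} and Demailly--Peternell--Schneider \cite{DPS} give
\[
0\leq (-1)^n\chi(X)\leq K_X^n.
\]
So $\chi(X)$ vanishes unless $X$ is of general type. These inequalities do not decide whether $\chi(X)$ can vanish when $X$ is of general type.

Li and Zheng conjectured that it cannot, provided that $X$ carries a K\"ahler metric of nonpositive holomorphic bisectional curvature \cite[Conjecture 4.1]{LZ}. They proposed this as a complex analogue of the Hopf conjecture. Their hypothesis implies that $\Omega^1_X$ is nef, and one can ask the same question assuming only nefness. For surfaces it is answered by the Miyaoka--Yau inequality \cite{Miy1,Yau}, which in any dimension bounds the second Chern class from below by the volume. In this paper we prove a bound of this kind for the third Chern class, and so answer the question for threefolds.

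The known approaches to strict positivity need more than nefness. If $\Omega^1_X$ is globally generated, one can count the zeros of a general one-form and apply Zhang's theorem \cite{Zh}. Akdenizli and Memariansorkhabi \cite{AM} treat nef logarithmic cotangent bundles which become ample after a twist by the boundary. Given a metric, one can study the Chern forms. The third Chern form of a Griffiths positive bundle is positive by Wan \cite{Wan}, while the top Chern form need not be in higher rank by Du \cite{Du}. A nef bundle, however, may have no sections and no semipositive metric. Moreover, a stable nef bundle can have $c_1^3>0$ and $c_3=0$ (Example \ref{ex:P3}). A proof must therefore use the fact that the bundle consists of differential forms. We do this by reduction modulo $p$.

\medskip

Let $X$ be a smooth complex projective variety of dimension $n\geq 3$, and let $D\subset X$ be a simple normal crossing divisor, possibly empty. Our main result concerns subsheaves of $\Omega^1_X(\log D)$, which need not be subbundles.

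\begin{theorem}\label{thm:main}
Let $E\subset \Omega^1_X(\log D)$ be a nef locally free subsheaf of rank $n$. If $n\geq 4$, assume also that $E$ is slope semistable with respect to $c_1(E)$. Then
\[
c_1(E)^n\leq (4n)^{13}\, c_3(E)\,c_1(E)^{n-3}.
\]
\end{theorem}

For the logarithmic cotangent bundle itself, the semistability assumption is a theorem of Guenancia and Taji \cite{GT}. This gives the first application.

\begin{theorem}\label{thm:log}
If $\Omega^1_X(\log D)$ is nef, then
\[
(K_X+D)^n\leq (4n)^{13}\, c_3\big(\Omega^1_X(\log D)\big)\,(K_X+D)^{n-3}.
\]
In particular, if $n=3$ then $(K_X+D)^3\leq -12^{13}\,\chi(X\setminus D)$.
\end{theorem}

In dimension three we obtain the answer to the question above.

\begin{theorem}\label{thm:hopf}
Let $X$ be a compact K\"ahler threefold with nef cotangent bundle. Then
\[
12^{-13}K_X^3\leq -\chi(X)\leq K_X^3 .
\]
If $X$ is of general type, all Chern numbers of $\Omega^1_X$ are positive. Otherwise they all vanish.
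\end{theorem}

The three-dimensional case of \cite[Conjecture 4.1]{LZ} is a special case. Since the constant does not depend on $X$, we also get a finiteness statement.

\begin{corollary}\label{cor:finite}
For every integer $e\neq 0$, the smooth projective threefolds with nef cotangent bundle and Euler characteristic $e$ have finitely many deformation types.
\end{corollary}

\begin{remark}
To our knowledge, even the non-vanishing of $c_3$ in Theorems \ref{thm:log} and \ref{thm:hopf} was not known. We have not tried to optimize the constant (see Example \ref{ex:ball}). For $n\geq 4$ our method does not reach the top Chern class, and we make no claim about $\chi(X)$ in those dimensions.
\end{remark}

The last application concerns singular varieties, and it is the reason for allowing subsheaves in Theorem \ref{thm:main}. Let $Z\subset U=X\setminus D$ be a closed irreducible subvariety of dimension three, with local Euler obstruction $Eu_Z$. The cotangent spaces of $Z_{\mathrm{reg}}$ embed it in the Grassmann bundle of rank three quotients of $\Omega^1_X(\log D)$. Let $\widehat Z$ be its closure there, let $E_Z$ be the tautological quotient bundle on $\widehat Z$, and put $g(Z)=c_1(E_Z)^3$.

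\begin{theorem}\label{thm:Eu}
If $\Omega^1_X(\log D)$ is nef, then
\[
12^{-13}g(Z)\leq -\chi(Eu_Z)\leq g(Z).
\]
Moreover, $\chi(U,\cP)\geq 12^{-13}g(Z)$ for every perverse sheaf $\cP$ on $U$ whose support has $Z$ as an irreducible component.
\end{theorem}

Here is the idea of the proof of Theorem \ref{thm:main}. Let $M$ be the kernel of the tautological quotient on $\bP(E)$. On a suitable complete intersection threefold in $\bP(E)$, the discriminant of $M\oplus\cO$ has degree proportional to $c_3(E)$, while its normalized third Chern character has the size of $c_1(E)c_2(E)$. Because $M$ consists of one-forms, its Frobenius pullback has an extension by $\cO$ which is almost semistable. If $c_3(E)$ is small, Riemann--Roch gives a twist of the dual of this extension more sections than semistability allows.

Several ingredients come from earlier work. The extension is the inverse Cartier transform \cite{DI,OV,LSZ} of a Higgs bundle of the type used by Simpson \cite{Sim}. Langer \cite{La3} used this transform to prove inequalities for $c_2$. Bounding $\ch_3$ by applying $\chi\leq h^0+h^2$ to pullbacks under maps of large degree is a method from the theory of stability conditions \cite{BMS}. Lemma \ref{lem:vanishing} is a statement about Frobenius amplitude in the spirit of Arapura \cite{Ara}.

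Section \ref{sec:2} collects the results that we quote. Theorem \ref{thm:main} is proved in Section \ref{sec:3}. The remaining statements are deduced in Section \ref{sec:4}, which ends with two examples.

\medskip

Varieties are defined over $\bC$ unless they carry a subscript $p$. Projective bundles parametrize one-dimensional quotients. We often omit pullbacks and restrictions from the notation.

\section{Preliminaries}\label{sec:2}

We recall what we need about nef classes, semistable sheaves, reduction modulo $p$, and logarithmic characteristic cycles.

\subsection{Nef bundles and nef divisors}\label{ss:nef}
If $E$ is a nef vector bundle on a smooth projective $n$-fold, then $c_i(E)c_1(E)^{n-i}\geq 0$ for all $i$. The same holds for a nef $\bQ$-twisted bundle \cite[Theorem 8.2.1]{Laz}. We write $E[\Delta]$ for the twist of $E$ by a $\bQ$-divisor $\Delta$. On a compact K\"ahler threefold, a nef bundle satisfies \cite[\S 2]{DPS}
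\begin{equation}\label{eq:DPS}
0\leq c_3(E)\leq c_1(E)c_2(E)\leq c_1(E)^3 .
\end{equation}

For nef $\bQ$-divisors $\alpha,\beta$ on a projective $d$-fold, we have the inequalities of Siu and of Khovanskii--Teissier \cite[Example 2.2.33 and Theorem 1.6.1]{Laz}:
\begin{equation}\label{eq:siu}
\vol(\alpha-\beta)\geq \alpha^d-d\,\alpha^{d-1}\beta,\qquad
\alpha\beta^{d-1}\geq(\alpha^d)^{1/d}(\beta^d)^{(d-1)/d}.
\end{equation}
We also use Fujita approximation \cite[Theorem 11.4.4]{Laz}. It says that on a suitable birational model, the pullback of a big $\bQ$-divisor is the sum of an effective $\bQ$-divisor and an ample one whose volume is as close as we wish to the original volume.

\subsection{Semistable sheaves}\label{ss:slopes}
Let $H_1,\dots,H_{d-1}$ be nef $\bQ$-divisors on a smooth projective $d$-fold, with numerically nonzero product. The degree of a torsion-free sheaf $\cF$ of rank $r$ is $c_1(\cF)H_1\cdots H_{d-1}$. Slopes, semistability and the finite numbers $\mu_{\max}$ and $\mu_{\min}$ are defined as usual. When all $H_i$ equal $H$, we speak of slopes with respect to $H$. Put $\operatorname{disc}(\cF)=2rc_2(\cF)-(r-1)c_1(\cF)^2$. The following facts hold over $\bC$; see \cite{HL,Miy2} and \cite[Theorem 3.2 and Corollary 5.4]{La1}.
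\begin{enumerate}
\item[(S1)] With respect to an ample class, $\mu_{\max}(\cF^{\otimes a})=a\,\mu_{\max}(\cF)$ for a vector bundle $\cF$.
\item[(S2)] Suppose the $H_i$ are ample and $m$ is large and divisible. Restriction to a general member of $|mH_1|$, polarized by $H_2,\dots,H_{d-1}$, preserves semistability and multiplies $\mu_{\max}$ by $m$.
\item[(S3)] If $\cF$ is semistable, then $\operatorname{disc}(\cF)H_2\cdots H_{d-1}\geq 0$.
\end{enumerate}
The next estimate, due to Langer \cite[Theorem 3.3]{La2}, holds in every characteristic.
\begin{enumerate}
\item[(S4)] For each $r$ there is a constant $b(r)$ such that, for a very ample divisor $H$ on a smooth projective threefold and a torsion-free sheaf $\cF$ of rank $r$,
\[
h^0(\cF)\leq \frac{rH^3}{6}\,\max\Big\{0,\ \frac{\mu_{\max}(\cF)}{H^3}+b(r)\Big\}^3 .
\]
\end{enumerate}
Finally, the Bogomolov--Sommese theorem \cite[Corollary 6.9]{EV} implies that an invertible subsheaf of $\Omega^j_X(\log D)$ is not big if $j<\dim X$.

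\subsection{Reduction modulo $p$}\label{ss:modp}
Finitely many complex projective varieties, divisors, coherent sheaves and maps have a flat model over a finitely generated subring of $\bC$, which we may take smooth over $\bZ$. We enlarge this ring finitely many times without comment. Smoothness, geometric integrality, normal crossings, ampleness, global generation and kernels of maps are then preserved on all geometric fibers. So are semistability and $\mu_{\max}$ for an ample polarization \cite{Mar}. We never use nefness of a reduction.

For each large prime $p$, we write $Y_p$ for the geometric fiber of a model of $Y$ over a closed point of characteristic $p$, and $F$ for its absolute Frobenius. As the base is smooth over $\bZ$, these fibers lift to the Witt vectors of length two, together with their divisors.

We need Serre vanishing in the following uniform form.

\begin{lemma}\label{lem:serre}
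Let $\cY$ be flat and projective over a noetherian ring. Let $\cA$ be an ample line bundle on $\cY$, let $\cN_1,\dots,\cN_l$ be globally generated line bundles, and let $\cF$ be a vector bundle. There is $s_0$ such that
$\cF\otimes\cA^{s}\otimes\cN_1^{a_1}\otimes\cdots\otimes\cN_l^{a_l}$
has no higher cohomology on any fiber, for all $s\geq s_0$ and all $a_i\geq 0$.
\end{lemma}

\begin{proof}
The relative spectrum of $\operatorname{Sym}(\bigoplus\cN_i)$ is closed in some $\cY\times\mathbb{A}^m$, so it is projective over a noetherian ring. Serre vanishing on it gives the vanishing on $\cY$ for all $a_i$ at once. The vanishing on the fibers follows by base change.
\end{proof}

\subsection{The logarithmic index formula}\label{ss:index}
Let $Z$ be a closed irreducible subvariety of $U=X\setminus D$. Denote by $\Lambda_Z$ the closure of its conormal variety in the total space of $\Omega^1_X(\log D)$. By Wu--Zhou \cite{WZ}, or by the degree zero part of \cite[Theorem 1.1]{MRWW},
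\begin{equation}\label{eq:index}
(-1)^{\dim Z}\chi(Eu_Z)=\Lambda_Z\cdot[\text{zero section}].
\end{equation}
If $\Omega^1_X(\log D)$ is nef, the right side is nonnegative \cite[\S 2]{DPS}. For a perverse sheaf $\cP$ on $U$, the characteristic cycle expresses $\chi(U,\cP)$ as a combination of the numbers \eqref{eq:index} with nonnegative integer coefficients. Each irreducible component of the support of $\cP$ has a positive coefficient.

\section{Frobenius pullbacks and the tautological kernel}\label{sec:3}

This section contains the proof of Theorem \ref{thm:main}. We first prove an inequality on an arbitrary threefold, and then construct a threefold in $\bP(E)$ to which it applies.

\subsection{An inequality for the third Chern character}
Let $M$ be a vector bundle of rank $n-1\geq 2$, and put $L=c_1(M)$. Define classes $\kappa_2,\kappa_3$ by
\[
\ch(\cO\oplus M^\vee)\,e^{L/n}=n+\kappa_2+\kappa_3+\cdots .
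\]
There is no term of degree one, and expanding gives
\begin{equation}\label{eq:kappa}
\begin{aligned}
\kappa_2&=\frac{n-1}{2n}L^2-c_2(M),\\
\kappa_3&=-\frac{(n-1)(n-2)}{6n^2}L^3+\frac{n-2}{2n}L\,c_2(M)-\frac12c_3(M).
\end{aligned}
\end{equation}

\begin{proposition}\label{prop:key}
Let $T$ be a smooth projective threefold with a simple normal crossing divisor $B$. Let $M$ be a vector bundle of rank $n-1$ on $T$, let $\theta\colon M\to\Omega^1_T(\log B)$ be a map of sheaves, and let $A$ be an ample $\bQ$-divisor with $A+L/n$ ample. Assume the following.
\begin{enumerate}
\item With respect to $A$, the bundle $M$ is semistable of nonnegative degree, and $\ker\theta$ has no subsheaf of positive degree.
\item $M^\vee(G)\cong\cE\otimes(\det\cE)^{2(n-2)}$ for a divisor $G$ and a nef vector bundle $\cE$.
\item Put $R=A+L/n-G$. There are a smooth surface $S\subset T$ with $|S|$ base point free, a rational number $c>0$, and an effective $\bQ$-divisor $Z$ on $S$, such that $R+cS$ is ample on $T$ and $R|_S-Z$ is ample on $S$.
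\end{enumerate}
Then
\[
A\kappa_2+\kappa_3\leq (n-1)\,c^2\,(S\cdot Z).
\]
\end{proposition}

Assumption (1) will bound an $h^0$, and assumptions (2) and (3) will bound an $h^2$. We begin with the first bound.

\begin{lemma}\label{lem:ext}
Under assumption \textup{(1)}, for every large $p$ there is an exact sequence
\[
0\to\cO\to V_p\to F^*M\to 0
\]
on $T_p$ such that $\mu_{\max}(V_p)-\mu_{\min}(V_p)$, taken with respect to $A$, is bounded independently of $p$.
\end{lemma}

\begin{proof}
Write $\Omega=\Omega^1_{T_p}(\log B_p)$. The lifting of $(T_p,B_p)$ modulo $p^2$ admits logarithmic Frobenius liftings on the members of an affine cover $\{U_i\}$. By \cite{DI} and \cite[\S\S 9--10]{EV}, these give $\cO$-linear maps $\zeta_i\colon F^*\Omega\to\Omega$ on $U_i$ and a cocycle of $\cO$-linear maps $h_{ij}\colon F^*\Omega\to\cO$ on $U_i\cap U_j$. For a local section $\omega$ of $\Omega$, the form $\zeta_i(F^*\omega)$ represents the image of $\omega$ under the inverse Cartier operator, and
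\[
d\,h_{ij}(F^*\omega)=\zeta_j(F^*\omega)-\zeta_i(F^*\omega).
\]
By the Cartier isomorphism, $\zeta_i(F^*\omega)$ is the differential of a rational function only if $\omega=0$.

Give $\cO\oplus F^*M$ on $U_i$ the logarithmic connection determined by
\[
\nabla(g,F^*m)=\big(dg+\zeta_i(F^*\theta(m)),\,0\big).
\]
The transition maps $(g,F^*m)\mapsto(g-h_{ij}(F^*\theta(m)),F^*m)$ respect these connections. They define an extension $V_p$ with a connection $\nabla\colon V_p\to V_p\otimes\Omega$. Its slope is $\mu(V_p)=p\deg M/n\geq0$.

We claim that $\mu(V')\leq\mu(V_p)$ for every nonzero subsheaf $V'\subset V_p$ preserved by $\nabla$. The image of $V'$ in $F^*M$ is preserved by the canonical connection. By Cartier descent, its saturation is $F^*\cN$ for a saturated subsheaf $\cN\subset M$, of rank $j$ say. Thus $\deg V'\leq p\deg\cN$. If $V'\cap\cO\neq0$, then $V'$ has rank $j+1$, and semistability of $M$ gives
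\[
\mu(V')\leq\frac{j}{j+1}\cdot\frac{p\deg M}{n-1}\leq\mu(V_p).
\]
Suppose that $V'\cap\cO=0$. For a rational section $m$ of $\cN$ there is a rational section $(g,F^*m)$ of $V'$. Its covariant derivative lies generically in $(V'\cap\cO)\otimes\Omega=0$. Hence $\zeta_i(F^*\theta(m))=-dg$, and so $\theta(m)=0$. Therefore $\cN\subset\ker\theta$ and $\deg V'\leq 0$. This proves the claim.

We finish with a standard argument; compare \cite{La1}. Let $0=V^0\subset V^1\subset\cdots\subset V^l=V_p$ be the Harder--Narasimhan filtration, with slopes $\mu_1>\dots>\mu_l$. By the claim, $\nabla$ does not preserve $V^i$ for $0<i<l$. So it induces a nonzero $\cO$-linear map $V^i\to(V_p/V^i)\otimes\Omega$. Embed $\Omega^1_T(\log B)$ as a subbundle of a sum of copies of $\cO(H)$, for a fixed ample divisor $H$. Then $\mu_i\leq\mu_{i+1}+HA^2$, and hence $\mu_1-\mu_l\leq(n-1)HA^2$.
\end{proof}

The next lemma explains the twist in assumption (2). What matters is that the exponent depends only on the rank.

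\begin{lemma}\label{lem:vanishing}
Let $\cE$ be a nef bundle of rank $r\geq2$ on a smooth projective variety $Y$ of dimension $d\geq2$, and put $\cG=\cE\otimes(\det\cE)^{2(r-1)}$. Let $\Gamma$ be a finitely generated group of divisors on $Y$. Let $\Pi\subset\Gamma\otimes\bR$ be the convex hull of finitely many ample $\bQ$-divisors, and let $\Phi\subset\Gamma\otimes\bR$ be bounded. Then for all large $p$,
\[
H^i\big(Y_p,(F^*\cG)(C)\big)=0\qquad\text{for } i\geq d-1 \text{ and all } C\in\Gamma\cap(p\Pi+\Phi).
\]
\end{lemma}

\begin{proof}
Let $\varpi\colon\mathrm{Fl}\to Y$ be the full flag bundle of $\cE$, with tautological quotients $Q_i$ of rank $i$. For $\lambda_1\geq\dots\geq\lambda_r\geq\lambda_{r+1}=0$, put $\cO(\lambda)=\bigotimes_i(\det Q_i)^{\lambda_i-\lambda_{i+1}}$. Over $\bC$ this line bundle is nef. Let $\omega=(1,0,\dots,0)$ and $\rho=(r-1,\dots,1,0)$. Then $\cO(\rho)$ is relatively ample.

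On $Y_p$, let $\St=\varpi_*\cO((p-1)\rho)$ be the bundle associated with the Steinberg module. By \cite[II.3.18, II.3.19 and II.4.5]{Jan}, the higher direct images of all $\cO(\lambda)$ vanish, and
\[
\St^\vee\cong\St\otimes(\det\cE)^{-(r-1)(p-1)},\qquad
F^*\cE\otimes\St\cong\varpi_*\cO\big(p\omega+(p-1)\rho\big).
\]
(For $r=2$, the second formula reads $F^*\cE\otimes\operatorname{Sym}^{p-1}\cE\cong\operatorname{Sym}^{2p-1}\cE$.)

Put $\cQ=\St\otimes\St^\vee$. The evaluation $e\colon\cQ\to\cO$ is surjective, and $a\otimes b\mapsto e(a)b-e(b)a$ maps $\cQ^{\otimes2}$ onto its kernel. Since $H^d$ is right exact, it suffices to show that $(F^*\cG)(C)\otimes\cQ^{\otimes k}$ has no higher cohomology for $k=1,2$.

Let $Y_k$ be the fiber product of $2k$ copies of $\mathrm{Fl}$ over $Y$. By the formulas above, the cohomology in question is that of $\cL_k^{p-1}\otimes\cL'(C)$ on the reduction of $Y_k$, where
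\[
\cL_k=\cO(\omega+\rho,\rho,\dots,\rho)\otimes(\det\cE)^{(2-k)(r-1)},\qquad
\cL'=\cO(\omega,0,\dots,0)\otimes(\det\cE)^{2(r-1)}.
\]
These line bundles do not depend on $p$. Over $\bC$, the bundle $\cL_k$ is nef and relatively ample.

Choose very ample multiples $A_1,\dots,A_l\in\Gamma$ of the vertices of $\Pi$. There are an integer $m>0$ and a finite set $\Phi'\subset\Gamma$ with the following property. For large $p$, each $C$ in the statement equals $\sum a_jA_j+C'$, with $C'\in\Phi'$, integers $a_j\geq 0$, and $a_j\geq p/m$ for at least one $j$. For that $j$ and $s=\lfloor(p-1)/m\rfloor$, the bundle $\cL_k^{p-1}\otimes\cL'(C)$ is the product of $(\cL_k^m(A_j))^s$, a nonnegative combination of the $A_i$, and one of finitely many fixed line bundles. Each $\cL_k^m(A_j)$ is ample over $\bC$, and hence on a model. Lemma \ref{lem:serre} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
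Let $\nu$ be a common denominator for $A$, $R$, $Z$ and $c$, chosen so that $\nu A$ is very ample. Let $p$ run through the large primes congruent to $1$ modulo $\nu$. Put $q=p-1$ and
\[
W_p=V_p^\vee(qR+pG)=V_p^\vee\big(q(A+L/n)+G\big).
\]
Frobenius pullback multiplies $\ch_i$ by $p^i$. So Riemann--Roch gives
\begin{equation}\label{eq:RR}
\chi(W_p)=p^3\Big(\frac{nA^3}{6}+A\kappa_2+\kappa_3\Big)+O(p^2).
\end{equation}
By Lemma \ref{lem:ext}, we have $\mu_{\max}(W_p)=pA^3+O(1)$ with respect to $A$. Applying (S4) with $H=\nu A$, we get
\begin{equation}\label{eq:h0}
h^0(W_p)\leq p^3\,\frac{nA^3}{6}+O(p^2).
\end{equation}

It remains to bound $h^2(W_p)$. Put $\cG=M^\vee(G)$ and $\cF=(F^*\cG)(qR)$. Then $\cF$ is a subbundle of $W_p$ with quotient $\cO(q(A+L/n)+G)$. The quotient has no higher cohomology for large $p$, so $h^2(W_p)\leq h^2(\cF)$. Put $J=cq$. Since $R+cS$ is ample, Lemma \ref{lem:vanishing} on $T$ gives $H^2(\cF(JS))=0$. The restriction sequences for $S$ therefore yield
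\begin{equation}\label{eq:steps}
h^2(\cF)\leq\sum_{j=1}^{J}h^1\big(S_p,\cF(jS)\big).
\end{equation}

We now work on $S$, and put $R'=R|_S-Z$. Choose effective divisors
\[
0=Z_0<Z_1<\dots<Z_l=qZ
\]
such that each $C_i=Z_i-Z_{i-1}$ is a prime divisor. We do this by repeating a fixed chain from $0$ to $\nu Z$, so that every $Z_i$ is at bounded distance from the segment $[0,qZ]$. For $1\leq j\leq J$, put
\[
\cF_{ij}=(F^*\cG)(qR'+Z_i+jS)\quad\text{on }S_p .
\]
Thus $\cF_{lj}$ is the restriction of $\cF(jS)$. Apply Lemma \ref{lem:vanishing} on $S$, with $\Pi$ the convex hull of the ample classes $R'$, $R'+2cS$, $R+cS$ and $R+2cS$. For large $p$ and all $i,j$, it gives
\[
H^1(\cF_{0j})=0,\qquad H^1\big(\cF_{ij}(JS)\big)=0,\qquad H^2\big(\cF_{i-1,j}(JS)\big)=0 .
\]
The last two equalities imply $H^1(\cF_{ij}(JS)|_{C_i})=0$. Some section of $\cO(JS)$ is nonzero on $C_i$. It embeds $\cF_{ij}|_{C_i}$ in $\cF_{ij}(JS)|_{C_i}$ with cokernel of length $(n-1)J(S\cdot C_i)$. Hence
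\[
h^1(\cF_{ij})-h^1(\cF_{i-1,j})\leq h^1(\cF_{ij}|_{C_i})\leq(n-1)J(S\cdot C_i).
\]
Summing over $i$, and then over $j$ in \eqref{eq:steps}, we obtain
\begin{equation}\label{eq:h2}
h^2(W_p)\leq(n-1)J^2q\,(S\cdot Z)=(n-1)c^2(S\cdot Z)\,q^3 .
\end{equation}
Now substitute \eqref{eq:RR}, \eqref{eq:h0} and \eqref{eq:h2} in $\chi\leq h^0+h^2$, divide by $p^3$, and let $p\to\infty$.
\end{proof}

\subsection{The tautological kernel}\label{ss:kernel}
In this subsection, $E$ is a vector bundle of rank $n\geq3$ on a smooth projective threefold $Y$, and $\Delta$ is a $\bQ$-divisor such that $E[\Delta]$ is ample. Differential forms play no role here. On $\pi\colon P=\bP(E)\to Y$ we have the exact sequence
\[
0\to M\to\pi^*E\to\cO(1)\to0 .
\]
The class $\xi=c_1(\cO(1))+\Delta$ is ample on $P$, and $K=c_1(E[\Delta])$ is ample on $Y$. For a class $\alpha$ of codimension three on $P$, write $\br{\alpha}=\alpha\,\xi^{n-1}/K^3$. Put
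\[
x=\frac{c_2(E[\Delta])K}{K^3},\qquad y=\frac{c_3(E[\Delta])}{K^3},\qquad \mu=\frac{\mu_{\max}(E)+\Delta K^2}{K^3},
\]
where slopes on $Y$ are taken with respect to $K$. Both $x$ and $y$ are nonnegative.

The direct images of the powers of $\xi$ are the Segre classes of $E[\Delta]$. Hence
\begin{equation}\label{eq:segre}
\br{K^3}=\br{\xi K^2}=1,\qquad\br{\xi^2K}=1-x,\qquad\br{\xi^3}=1-2x+y .
\end{equation}
Write $m_i=c_i(M[\Delta])$, so that $m_1=K-\xi$ and $m_i=c_i(E[\Delta])-\xi m_{i-1}$. From \eqref{eq:segre} we find
\begin{equation}\label{eq:table}
\begin{gathered}
\br{m_1K^2}=0,\qquad\br{m_1\xi K}=x,\qquad\br{m_1\xi^2}=x-y,\\
\br{m_1^2K}=-x,\qquad\br{m_1^2\xi}=\br{m_2\xi}=y,\qquad\br{m_2K}=\br{m_3}=0 .
\end{gathered}
\end{equation}
For the rest of this subsection we assume that
\begin{equation}\label{eq:small}
y\leq\frac1{50}\qquad\text{and}\qquad\mu\leq\frac1n+\frac1{50n^2}.
\end{equation}
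Then $\mu<0.34$. Also $x\leq0.51$, because $\br{\xi^3}>0$.

\begin{lemma}\label{lem:stable}
Let $\tau>0$ be rational with $\tau\geq2n^3y$. Then $M$ is semistable for the polarization consisting of $n-1$ copies of $\xi$ and two copies of $\xi+\tau K$.
\end{lemma}

\begin{proof}
Let $\cN\subset M$ be a saturated subsheaf of rank $j$, with $1\leq j\leq n-2$. Put
\[
\gamma=c_1(\cN)-\frac{j}{n-1}c_1(M)=c_1(\cN[\Delta])-\frac{j}{n-1}m_1 .
\]
We have to show that $\br{\gamma(\xi+\tau K)^2}\leq0$.

Write $\det\cN=\cO(-a)\otimes\pi^*\cL$. There is a nonzero map $\cL\to\pi_*(\wedge^jM\otimes\cO(a))$. On a fiber of $\pi$ we have $\wedge^jM\otimes\cO(a)=\Omega^j(a+j)$, so $a\geq1$. Moreover, $\cL$ embeds in $\wedge^jE\otimes\operatorname{Sym}^aE\subset E^{\otimes(a+j)}$. By (S1),
\[
c_1(\cN[\Delta])=-a\xi+\beta,\qquad\text{where }\beta=c_1(\cL)+(a+j)\Delta\ \text{ satisfies }\ \beta K^2\leq(a+j)\mu K^3 .
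\]
Note that $\br{\beta K^2}=\br{\beta\xi K}=\beta K^2/K^3$ and that $\mu<1-x$. Using $a\geq1$, we obtain
\begin{equation}\label{eq:gap1}
\br{\gamma K^2}\leq(j+1)\mu-1<0
\end{equation}
and
\begin{equation}\label{eq:gap2}
\begin{aligned}
\br{\gamma\xi K}&\leq(j+1)\mu-(1-x)-\frac{jx}{n-1}\\
&=-(n-1-j)\Big(\frac1n-\frac{x}{n-1}\Big)+(j+1)\Big(\mu-\frac1n\Big)\leq-\frac1{5n}.
\end{aligned}
\end{equation}
The last step uses \eqref{eq:small} and $x/(n-1)\leq0.765/n$.

Let $t$ be the supremum of $\br{\gamma\xi^2}/|\br{\gamma\xi K}|$ over all $\cN$. By \eqref{eq:gap1} and \eqref{eq:gap2}, it is enough to prove $t\leq4n^3y$, and we may assume $t>0$. The numerators are bounded above, and numerators and denominators lie in a fixed discrete subgroup of $\bQ$. So $t$ is finite and is attained by some $\cN$, which we now fix.

Put $h=\xi+tK$. For the polarization $(h,\xi,\dots,\xi)$, the bundle $M$ is semistable and $\cN$ has the same slope as $M$. Thus $\cN$ and $M/\cN$ are semistable. With $r=n-1$, we have the identity
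\[
\frac{\operatorname{disc}(M)}{r}=\frac{\operatorname{disc}(\cN)}{j}+\frac{\operatorname{disc}(M/\cN)}{r-j}-\frac{r}{j(r-j)}\gamma^2 .
\]
The discriminant is invariant under twisting, so \eqref{eq:table} gives $\br{\operatorname{disc}(M)\xi}=ny$. By (S3),
\begin{equation}\label{eq:gamma}
-\br{\gamma^2\xi}\leq\frac{j(r-j)}{r^2}\,ny\leq\frac{ny}{4}.
\end{equation}

Consider the form $(\alpha,\alpha')=\br{\alpha\alpha'\xi}$ on divisor classes. By the Hodge index theorem it is negative semidefinite on $h^\perp$, and $\gamma\in h^\perp$. The projection $K'$ of $K$ to $h^\perp$ satisfies
\[
-(K',K')=\frac{(K,\xi)^2-(K,K)(\xi,\xi)}{(h,h)}\leq\frac{(1-x)^2}{2t(1-x)}\leq\frac1{2t}.
\]
The Cauchy--Schwarz inequality, together with \eqref{eq:gap2} and \eqref{eq:gamma}, now gives
\[
\frac1{25n^2}\leq(\gamma,K)^2=(\gamma,K')^2\leq\frac{ny}{8t}.
\]
Hence $t\leq4n^3y$.
\end{proof}

The class $\xi-\varepsilon K$ need not be nef for any uniform $\varepsilon>0$. The next lemma shows that over a general surface in $Y$, its divisorial fixed part has size $O(\varepsilon^2)$.

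\begin{lemma}\label{lem:fixed}
Let $\Sigma\in|mK|$ be general, with $m$ large and divisible, and put $W=\pi^{-1}(\Sigma)$. Let $0<\varepsilon\leq1/(10n)$ be rational. There is an effective $\bQ$-divisor $Z_W$ on $W$ with
\[
Z_W\,\xi^{n-1}K\leq15n\,\varepsilon^2\,mK^3,
\]
such that a positive multiple of $\xi-\varepsilon K-Z_W$ is the class of a linear system on $W$ whose base locus has codimension at least two.
\end{lemma}

\begin{proof}
Put $d=\dim W=n+1$ and $v=1-x\geq0.49$. In this proof we divide all intersection numbers and volumes on $W$ and $\Sigma$ by $mK^3$. Then $\xi^d=v$ and $\xi^nK=1$.

Let $Z'$ be an effective divisor on $W$. It is defined by an invertible subsheaf of $\operatorname{Sym}^aE|_\Sigma$ for some $a\geq0$. By (S1) and (S2), its class is $a\xi-\beta$, where $b=\beta K$ satisfies $b\leq a\mu$. We have $Z'\xi^n=av-b$ and $Z'\xi^{n-1}K=a-b$. Since $5v-1-4\mu>0$, it follows that
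\begin{equation}\label{eq:compare}
Z'\xi^{n-1}K\leq5\,Z'\xi^n .
\end{equation}

Put $u=d\varepsilon/v$, so $u\leq1/2$. By \eqref{eq:siu}, $\vol(\xi-\varepsilon K)\geq v(1-u)>0$. Take a Fujita approximation $f^*(\xi-\varepsilon K)=H'+Z''$, with $H'$ ample and $Z''$ effective, and put $Z_W=f_*Z''$. A multiple of $f_*H'$ is base point free on the open set over which $f$ is an isomorphism. This gives the assertion about the base locus.

By \eqref{eq:siu} again, up to an error that can be made arbitrarily small,
\[
H'\cdot f^*\xi^n\geq v(1-u)^{1/d}\geq v\Big(1-\frac{u+u^2}{d}\Big)=v-\varepsilon-\frac{d\varepsilon^2}{v}.
\]
The left side equals $v-\varepsilon-Z_W\xi^n$. As $d/v<3n$, we can arrange that $Z_W\xi^n\leq3n\varepsilon^2$. The lemma follows from \eqref{eq:compare}.
\end{proof}

\subsection{Proof of the main theorem}
We first check that semistability is automatic in dimension three.

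\begin{lemma}\label{lem:auto}
Let $\dim X=3$, and let $E\subset\Omega^1_X(\log D)$ be a nef locally free subsheaf of rank three with $K=c_1(E)$ big. Then $E$ is semistable with respect to $K$.
\end{lemma}

\begin{proof}
Let $\cN\subset E$ be saturated of rank $j\in\{1,2\}$, and put $Q=c_1(E/\cN)$. We need $QK^2\geq(3-j)K^3/3$. Pass to a smooth birational model, enlarge the boundary, pull back $E$, and saturate $\cN$. This does not change $QK^2$, so we may assume that $E/\cN$ is locally free. Then $Q$ is nef. Put $a_i=Q^iK^{3-i}\geq0$.

If $j=2$, then $K-Q=c_1(\cN)$ is not big by Bogomolov--Sommese. So $a_0\leq3a_1$ by \eqref{eq:siu}.

Let $j=1$, let $H$ be an ample $\bQ$-divisor, and let $S$ be a general member of a very ample multiple of $H$. Then $\cN|_S$ embeds in $\Omega^1_S(\log D|_S)$, so it is not big. Therefore $(K-Q)^2H$ and $(K-Q)KH$ are not both positive. By continuity, the same is true for nef $H$. Taking $H=Q$ gives $a_1-2a_2+a_3\leq0$ or $a_1\leq a_2$, and in both cases $a_2\geq a_1/2$. Taking $H=K$ gives $a_0\leq2a_1-a_2$ or $a_0\leq a_1$, and in both cases $a_0\leq3a_1/2$.
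\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $K_0=c_1(E)$. We may assume $K_0^n>0$, since the right side of the asserted inequality is nonnegative. By hypothesis or by Lemma \ref{lem:auto}, $E$ is semistable with respect to $K_0$. Put
\[
x_0=\frac{c_2(E)K_0^{n-2}}{K_0^n},\qquad y_0=\frac{c_3(E)K_0^{n-3}}{K_0^n}.
\]
By (S3), $x_0\geq(n-1)/(2n)\geq1/3$. Suppose for a contradiction that $y_0<(4n)^{-13}$. Set
\[
\varepsilon=2^{-15}n^{-8},\qquad N=\frac{2n^2}{\varepsilon}+2n,\qquad\text{so that}\quad N+1\leq2^{17}n^{10}.
\]

Fix an ample divisor $H$ on $X$ and a small rational number $\delta>0$. Put $\Delta=\delta H$ and $K=K_0+n\Delta$. Let $Y\subset X$ be a general complete intersection of $n-3$ large multiples of $K$, chosen as in (S2). We apply Section \ref{ss:kernel} to $E|_Y$ and $\Delta$, and keep its notation. Write also $\xi_0=\xi-\Delta$ and $L=c_1(M)=K_0-\xi_0$.

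For a class $\alpha$ defined on the projective bundle over $X$, we have $\br{\alpha}=\alpha\,\xi^{n-1}K^{n-3}/K^n$, computed there. So these numbers depend continuously on $\delta$, including at $\delta=0$. In particular $x\to x_0$ and $y\to y_0$ as $\delta\to0$. Expanding $K^{n-1}$ in powers of $\delta$, and using that $\mu_{\max}(E)$ is finite for each product of copies of $K_0$ and $H$, we also get $\mu\leq1/n+O(\delta)$. Hence \eqref{eq:small} holds for small $\delta$, and so does $y<(4n)^{-13}$.

Put $A=N\xi+K/100$. Since $2n^3yN<2^{-8}<1/100$, Lemma \ref{lem:stable} applies with $\tau=1/(100N)$. Choose $m$, $\Sigma$, $W$ and $Z_W$ as in Lemma \ref{lem:fixed}. After that, let $T\subset P$ be a general complete intersection of $n-1$ large multiples of $\xi$, say of class $e\,\xi^{n-1}$. It is a smooth threefold, surjective and generically finite over $Y$. The preimage $B\subset T$ of $D$ has simple normal crossings. Pullback of forms gives a map
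\[
\theta\colon M|_T\subset E|_T\to\Omega^1_T(\log B).
\]
The class $A+L/n=(N-\tfrac1n)\xi+K/100+(K_0+\Delta)/n$ is ample. We verify the three assumptions of Proposition \ref{prop:key}.

(1) By Lemma \ref{lem:stable} and (S2), $M|_T$ is semistable with respect to $A$. By \eqref{eq:table}, $\br{LA^2}$ tends to $N^2(x_0-y_0)+Nx_0/50>0$ as $\delta\to0$. So the degree is positive for small $\delta$. The sheaf $\ker\theta$ embeds in the pullback of the conormal bundle of $Y$ in $X$. That bundle is a sum of line bundles of negative degree, so $\ker\theta$ has no subsheaf of positive degree.

(2) The bundle $\cE=M^\vee\otimes\det E$ is a quotient of $E^\vee\otimes\det E=\wedge^{n-1}E$, so it is nef. Its first Chern class is $(n-2)K_0+\xi_0$. So assumption (2) holds with
\[
G=\big(1+2(n-2)^2\big)K_0+2(n-2)\xi_0 .
\]

(3) We have $R=A+L/n-G=A-a\xi_0-bK_0$, with $0<a<2n$ and $0<b<2n^2$. By the choice of $N$,
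\[
R=\frac{2n^2}{\varepsilon}(\xi-\varepsilon K)+A',
\]
where $A'=(2n-a)\xi+(2n^2+\tfrac1{100}-b)K+(a+nb)\Delta$ is ample. Put
\[
S=T\cap W,\qquad c=\frac{2n^2}{m},\qquad Z=\frac{2n^2}{\varepsilon}\,Z_W|_S .
\]
The surface $S$ is smooth and moves in a base point free system of class $mK$ on $T$. The class $R+cS=(2n^2/\varepsilon)\xi+A'$ is ample. Since $T$ is general, $Z$ is an effective $\bQ$-divisor, and $S$ meets the base locus in Lemma \ref{lem:fixed} in a finite set. So $\xi-\varepsilon K-Z_W$ is nef on $S$, and $R|_S-Z$ is ample.

Proposition \ref{prop:key} and Lemma \ref{lem:fixed} now give
\[
eK^3\,\br{A\kappa_2+\kappa_3}\leq(n-1)\cdot\frac{4n^4}{m^2}\cdot m\cdot\frac{2n^2}{\varepsilon}\cdot e\cdot15n\,\varepsilon^2mK^3 ,
\]
where $K^3$ is computed on $Y$. That is,
\begin{equation}\label{eq:upper}
\br{A\kappa_2+\kappa_3}\leq120\,n^8\varepsilon<\frac1{250}.
\end{equation}

Let $\delta\to0$. In the limit the $m_i$ are the Chern classes of $M$, and \eqref{eq:table} gives $\br{L^3}=-x_0-y_0$ and $\br{Lc_2(M)}=-y_0$. Also $1/3\leq x_0\leq0.51$. By \eqref{eq:kappa},
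\begin{gather*}
\br{\kappa_2\xi}=-\frac{n+1}{2n}y_0\geq-y_0,\qquad\br{\kappa_2K}=-\frac{n-1}{2n}x_0\geq-\frac12,\\
\br{\kappa_3}=\frac{(n-1)(n-2)}{6n^2}(x_0+y_0)-\frac{n-2}{2n}y_0\geq\frac1{81}-y_0 .
\end{gather*}
Since $(N+1)y_0<2^{-9}n^{-3}<1/1000$, the limit of the left side of \eqref{eq:upper} is at least
\[
\frac1{81}-\frac1{200}-\frac1{1000}>\frac1{250}.
\]
This contradiction proves the theorem.
\end{proof}

\section{Applications and Examples}\label{sec:4}

We now deduce the other results of the introduction from Theorem \ref{thm:main}.

\begin{proof}[Proof of Theorem \ref{thm:log}]
We may assume that the nef divisor $K_X+D$ is big. Then $(X,D)$ is a minimal log canonical pair of log general type. For such a pair, Guenancia and Taji \cite{GT} prove that the logarithmic tangent sheaf is slope semistable with respect to $K_X+D$. So Theorem \ref{thm:main} applies to $E=\Omega^1_X(\log D)$. For $n=3$, formula \eqref{eq:index} with $Z=U$ gives $c_3(E)=-\chi(X\setminus D)$.
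\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hopf}]
The canonical bundle is nef, so it is big if and only if $K_X^3>0$. If $K_X^3=0$, all Chern numbers vanish by \eqref{eq:DPS}. If $K_X^3>0$, then $X$ is Moishezon and K\"ahler, hence projective. Theorem \ref{thm:log} with $D=\emptyset$ and \eqref{eq:DPS} then give all the assertions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
Let $X$ be such a threefold. By Theorem \ref{thm:hopf}, $0<K_X^3\leq12^{13}|e|$. As $\Omega^1_X$ is nef, $X$ contains no rational curves, so the big and nef divisor $K_X$ is ample \cite{Kaw}. Its Hilbert polynomial is determined by $K_X^3$ and $K_Xc_2(X)$, and $0\leq K_Xc_2(X)\leq K_X^3$ by \eqref{eq:DPS}. So only finitely many Hilbert polynomials occur. By Matsusaka's theorem \cite{Mat}, polarized manifolds with a given Hilbert polynomial form a bounded family.
\end{proof}

For singular varieties, the logarithmic index formula turns the Euler characteristic into a Chern number of a nef sheaf of forms.

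\begin{proof}[Proof of Theorem \ref{thm:Eu}]
Choose a projective resolution $Z'\to\widehat Z$ which is an isomorphism over $Z_{\mathrm{reg}}$, and such that $D'=Z'\setminus Z_{\mathrm{reg}}$ is a simple normal crossing divisor. Let $f\colon Z'\to X$ be the induced map. On $Z'$ we have an exact sequence of vector bundles
\[
0\to\cN\to f^*\Omega^1_X(\log D)\to E_Z\to0 ,
\]
which shows that $E_Z$ is nef. The map $f^*\Omega^1_X(\log D)\to\Omega^1_{Z'}(\log D')$ kills $\cN$ over $Z_{\mathrm{reg}}$, and hence everywhere. It therefore embeds $E_Z$ in $\Omega^1_{Z'}(\log D')$. By Theorem \ref{thm:main} and \eqref{eq:DPS},
\[
12^{-13}g(Z)\leq c_3(E_Z)\leq g(Z).
\]
The total space of $\cN$ maps properly and birationally onto $\Lambda_Z$. So the right side of \eqref{eq:index} is the intersection number of this subbundle with the zero section of $f^*\Omega^1_X(\log D)$, which is $c_3(E_Z)$. Hence $-\chi(Eu_Z)=c_3(E_Z)$. The statement about perverse sheaves follows from Section \ref{ss:index}, because the other components of the characteristic cycle contribute nonnegatively.
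\end{proof}

The first example shows that the differential forms are essential. The second limits how far the constants can be improved.

\begin{example}[A nef bundle with $c_3=0$]\label{ex:P3}
The bundle $E=\Omega^1_{\bP^3}(2)$ is globally generated and stable. If $h$ is the hyperplane class, then
\[
c(E)=\frac{(1+h)^4}{1+2h}=1+2h+2h^2 .
\]
So $c_1(E)^3=8$ and $c_3(E)=0$. Every step in the proof of Theorem \ref{thm:main} applies to $E$, except for the construction of $\theta$. The theorem thus shows that no pullback of $E$ under a generically finite surjective map from a smooth projective threefold $X$ embeds in a sheaf $\Omega^1_X(\log D)$.
\end{example}

\begin{example}[Ball quotients and theta divisors]\label{ex:ball}
For a smooth compact ball quotient $X$ of dimension $n$, Hirzebruch proportionality gives $c(\Omega^1_X)=(1+K_X/(n+1))^{n+1}$ in rational cohomology. Hence
\[
K_X^n=\frac{6(n+1)^2}{n(n-1)}\,c_3(\Omega^1_X)\,K_X^{n-3}.
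\]
For $n=3$ this says $K_X^3=-16\chi(X)$. So the constant $12^{13}$ in Theorem \ref{thm:hopf} cannot be replaced by a number less than $16$. We do not know whether $16$ works. At the other end, a smooth ample divisor $X$ in an abelian fourfold has globally generated cotangent bundle with $c(\Omega^1_X)=(1-K_X)^{-1}$. It satisfies $K_X^3=-\chi(X)$, so the upper bound in Theorem \ref{thm:hopf} is attained.
\end{example}

\begin{thebibliography}{MRWW}

\bibitem[AM]{AM} M.~Akdenizli and S.~Memariansorkhabi, \emph{Euler characteristics of perverse sheaves on complex ball quotients}, arXiv:2611.31124.

\bibitem[Ara]{Ara} D.~Arapura, \emph{Frobenius amplitude and strong vanishing theorems for vector bundles}, Duke Math. J. \textbf{121} (2004).

\bibitem[BMS]{BMS} A.~Bayer, E.~Macr\`i and P.~Stellari, \emph{The space of stability conditions on abelian threefolds, and on some Calabi--Yau threefolds}, Invent. Math. \textbf{206} (2016).

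\bibitem[BG]{BG} S.~Bloch and D.~Gieseker, \emph{The positivity of the Chern classes of an ample vector bundle}, Invent. Math. \textbf{12} (1971).

\bibitem[DI]{DI} P.~Deligne and L.~Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. \textbf{89} (1987).

\bibitem[DPS]{DPS} J.-P.~Demailly, T.~Peternell and M.~Schneider, \emph{Compact complex manifolds with numerically effective tangent bundles}, J. Algebraic Geom. \textbf{3} (1994).

\bibitem[Du]{Du} Y.-H.~Du, \emph{Griffiths positivity does not imply positivity of the top Chern form}, arXiv:2610.05931.

\bibitem[EV]{EV} H.~Esnault and E.~Viehweg, \emph{Lectures on vanishing theorems}, DMV Seminar 20, Birkh\"auser, 1992.

\bibitem[FL]{FL} W.~Fulton and R.~Lazarsfeld, \emph{Positive polynomials for ample vector bundles}, Ann. of Math. \textbf{118} (1983).

\bibitem[GT]{GT} H.~Guenancia and B.~Taji, \emph{Orbifold stability and Miyaoka--Yau inequality for minimal pairs}, Geom. Topol. \textbf{26} (2022).

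\bibitem[HL]{HL} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem[Jan]{Jan} J.~C.~Jantzen, \emph{Representations of algebraic groups}, 2nd ed., American Mathematical Society, 2003.

\bibitem[Kaw]{Kaw} Y.~Kawamata, \emph{On the length of an extremal rational curve}, Invent. Math. \textbf{105} (1991).

\bibitem[LSZ]{LSZ} G.~Lan, M.~Sheng and K.~Zuo, \emph{Nonabelian Hodge theory in positive characteristic via exponential twisting}, Math. Res. Lett. \textbf{22} (2015).

\bibitem[La1]{La1} A.~Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. \textbf{159} (2004).

\bibitem[La2]{La2} A.~Langer, \emph{Moduli spaces of sheaves in mixed characteristic}, Duke Math. J. \textbf{124} (2004).

\bibitem[La3]{La3} A.~Langer, \emph{Bogomolov's inequality for Higgs sheaves in positive characteristic}, Invent. Math. \textbf{199} (2015).

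\bibitem[Laz]{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[LZ]{LZ} P.~Li and F.~Zheng, \emph{Chern class inequalities on polarized manifolds and nef vector bundles}, Int. Math. Res. Not. (2022); arXiv:2004.09224.

\bibitem[Mar]{Mar} M.~Maruyama, \emph{Openness of a family of torsion free sheaves}, J. Math. Kyoto Univ. \textbf{16} (1976).

\bibitem[Mat]{Mat} T.~Matsusaka, \emph{Polarized varieties with a given Hilbert polynomial}, Amer. J. Math. \textbf{94} (1972).

\bibitem[MRWW]{MRWW} L.~Maxim, J.~I.~Rodriguez, B.~Wang and L.~Wu, \emph{Logarithmic cotangent bundles, Chern--Mather classes, and the Huh--Sturmfels involution conjecture}, Comm. Pure Appl. Math. \textbf{77} (2024).

\bibitem[Miy1]{Miy1} Y.~Miyaoka, \emph{On the Chern numbers of surfaces of general type}, Invent. Math. \textbf{42} (1977).

\bibitem[Miy2]{Miy2} Y.~Miyaoka, \emph{The Chern classes and Kodaira dimension of a minimal variety}, in Algebraic geometry, Sendai 1985, Adv. Stud. Pure Math. \textbf{10} (1987).

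\bibitem[OV]{OV} A.~Ogus and V.~Vologodsky, \emph{Nonabelian Hodge theory in characteristic $p$}, Publ. Math. IH\'ES \textbf{106} (2007).

\bibitem[Sim]{Sim} C.~Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. \textbf{1} (1988).

\bibitem[Wan]{Wan} X.~Wan, \emph{Positivity of the third Chern form for Griffiths positive vector bundles}, arXiv:2601.10424.

\bibitem[WZ]{WZ} L.~Wu and P.~Zhou, \emph{Log $\mathcal{D}$-modules and index theorems}, Forum Math. Sigma \textbf{9} (2021).

\bibitem[Yau]{Yau} S.-T.~Yau, \emph{Calabi's conjecture and some new results in algebraic geometry}, Proc. Nat. Acad. Sci. U.S.A. \textbf{74} (1977).

\bibitem[Zh]{Zh} Q.~Zhang, \emph{Global holomorphic one-forms on projective manifolds with ample canonical bundles}, J. Algebraic Geom. \textbf{6} (1997).

\end{thebibliography}

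\end{document}
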